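# Zdunik's theorem and Milnor's multiplier conjecture in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an endomorphism of $\mathbf P^k$ is a quotient of an affine map if and only if the Jacobians of its cycles, outside a proper algebraic subset, lie in one number field. This is also equivalent to the logarithm of its Jacobian being cohomologous to a constant for the equilibrium measure. For $k=1$ these are theorems of Huguin and Zdunik, and the first contains a conjecture of Milnor proved by Ji and Xie.

## 1. Introduction

Milnor [Mi] classified the rational maps that are quotients of affine maps: power, Chebyshev and Lattès maps. He conjectured that no other rational map has only integer multipliers. Rong [Ro] extended the classification of Lattès maps to $\mathbf P^2$, and the underlying quotients of abelian varieties are now known in all dimensions [AL]. This paper solves the recognition problem in all dimensions.

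Let $f$ be a holomorphic endomorphism of $X=\mathbf P^k$ of degree $d\ge2$. Let $\mu$ be its equilibrium measure and $J=\operatorname{supp}\mu$. Let $L=\int\log|\operatorname{Jac}f|\,d\mu$ be the sum of the Lyapunov exponents, where the complex Jacobian is measured in the Fubini–Study metric. For a point $p$ of period $n$ put
$$\rho(p)=\det D_pf^n,\qquad \chi(p)=\tfrac1n\log|\rho(p)|.$$

We call $f$ **exceptional** if $f^*\Omega=\lambda\Omega$ for some $\lambda\in\mathbf C^*$ and some nonzero rational section $\Omega$ of $K_X^{\otimes m}$, $m\ge1$. Such a map is postcritically finite with parabolic orbifold (§7, Step 1).

**Theorem A.** *The following are equivalent.*

1. *$f$ is exceptional.*
2. *$f$ is a quotient of an affine map. That is, $f\circ\Psi=\Psi\circ\Lambda$, where $\Lambda$ is affine, $\Psi:\mathbf C^k\to X$ is holomorphic with image the complement of a proper algebraic set, and the fibres of $\Psi$ are discrete and are the orbits of a group of volume-preserving affine maps.*
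3. *$\log|\operatorname{Jac}f|=L+u\circ f-u$ for some $u\in L^2(\mu)$.*
4. *$\chi$ is constant on the repelling periodic points of $J$ outside some proper algebraic set.*
5. *One number field contains $\rho(p)$ for all periodic points $p$ outside some proper algebraic set.*
6. *There are a finitely generated field $H\subset\mathbf C$ and an integer $D_0$ such that, for each repelling periodic point $p\in J$ outside some proper algebraic set, some positive integer power of $|\rho(p)|$ has degree at most $D_0$ over $H$.*

Only determinants are constrained, not individual eigenvalues, and $f$ need not be defined over $\overline{\mathbf Q}$.

**Corollary B.** *If $f$ is not exceptional, there is $\varepsilon>0$ such that the repelling periodic points of $J$ with $\chi>L+\varepsilon$, and those with $\chi<L-\varepsilon$, are both Zariski dense. Moreover, the finite values of $\chi$ span an infinite-dimensional $\mathbf Q$-vector space.*

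**Corollary C.** *If all the numbers $\rho(p)$ are nonzero and lie in one number field, then $f$ is a Lattès map.*

### Previous results

For $k=1$, Zdunik proved (3)⇒(1) [Zd1] and found cycles with $\chi>L$ for nonexceptional maps [Zd2]. Ji and Xie [JX] proved Milnor's conjecture, and Huguin [Hu] proved (5)⇒(1). Ji, Xie and G.-R. Zhang [JXZ] treated moduli of multipliers. Condition (6) is due to G.-R. Zhang [Zh].

For $k\ge2$, the only arithmetic characterizations I know concern regular polynomial skew products of $\mathbf C^2$. They are due to Y. Zhang and G.-R. Zhang; see [Zh, Theorems 1.6 and B]. Berteloot and Dupont [BeD] proved that $f$ is Lattès when $L$ has its minimal value $\frac k2\log d$. Dupont [Du] proved that (3) is the only obstruction to a nondegenerate central limit theorem for $\log|\operatorname{Jac}f|$. Theorem A identifies exactly when that obstruction occurs.

**What is new** is that each of (3)–(6) implies (1), for every endomorphism in every dimension. The proof of (1)⇒(2) adapts the approach of Dinh and Sibony [DS1] to commuting maps. Related structure theorems are in [MYY] and [JSX].

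### Method

The hypotheses give information only on $J$, which may miss the critical set and may lie in a Levi-flat hypersurface. Analytic continuation from $J$ therefore does not suffice.

We attach a covector to almost every backward orbit. A zero estimate shows that the affine hull of these covectors depends *rationally* on the base point (§3). This produces an invariant rational fibration along whose fibres the Jacobian is cohomologous to a constant (§4). Both statements hold for every $f$. Under (3), the base acquires a real structure in which certain covectors are both real and imaginary, so the base is a point (§5).

## 2. Inverse branches and periodic points

We use the following standard facts; see [DS2] and [BrD].

**(F1)** Let $P$ be a polynomial lift of $f$. The Green function $G$ satisfies $G\circ P=dG$, and $G-\log\|\cdot\|$ is bounded. The Green current $T$ has continuous potentials and satisfies $f^*T=dT$. The measure $\mu=T^k$ is mixing and satisfies $f^*\mu=d^k\mu$. Quasi-psh functions belong to $L^2(\mu)$, and local proper analytic sets have measure zero. The number $L$ is upper semicontinuous in $f$.

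**(F2)** There is a proper algebraic set $E=f^{-1}(E)$ such that the iterated preimages of any point outside $E$ equidistribute towards $\mu$. Repelling periodic points of $J$ are Zariski dense.

**(F3)** Let $(\hat X,\hat f,\hat\mu)$ be the natural extension. Its points are the histories $\hat x=(x_{-n})_{n\ge0}$. The conditional measure $\hat\mu_x$ on histories of $x$ chooses each successive preimage uniformly. For almost every $\hat x$, the inverse branches $f_{\hat x}^{-n}$ sending $x_0$ to $x_{-n}$ are defined on a common neighbourhood of $x_0$. For any fixed $\varepsilon>0$, they are $O(d^{-n/2}e^{\varepsilon n})$-Lipschitz near $x_0$.

"Typical" means belonging to a suitable set of full measure. In particular, for a typical history and every $\ell\geq1$, the sequence $(x_{-\ell n})$ accumulates at $x_0$.

The logarithm of the distance to a hypersurface is $\mu$-integrable, so typical histories approach it at most subexponentially. Hence, for any rational 1-form $\beta$ and typical $\hat x$,
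$$(f_{\hat x}^{-n})^*\beta=O(d^{-n/4})\quad\text{uniformly near }x_0.\tag{2.1}$$

Fix an affine chart $\mathbf C^k$ with its standard $k$-form $dx$. Write $f^*dx=j\,dx$ and $\phi=\log|j|-L$. Then $\phi$ differs from $\log|\operatorname{Jac}f|-L$ by an $L^2$ coboundary. Define
$$\theta(\hat x)=\sum_{n\ge1}\big((f_{\hat x}^{-n})^*d\log j\big)(x_0)\in T^*_{x_0}X .$$
It satisfies
$$f^*\theta(\hat f\hat x)=\theta(\hat x)+d\log j(x_0).\tag{2.2}$$

A **box** consists of a ball $B\subset\mathbf C^k$ and a closed set $\mathcal T$ of sequences $t=(t_n)_{n\geq0}$ of holomorphic maps $2B\to X$, with $t_0=\mathrm{id}$ and $f\circ t_{n+1}=t_n$. We require, for one constant $C$ and all $n\ge1$, that

- $t_n(2B)$ lies in the chart and avoids the zeros and poles of $j$;
- $\operatorname{Lip}t_n\le Cd^{-n/4}$ and $\|t_n^*d\log j\|\le Cd^{-n/4}$.

Distinct branches of $f^{-n}$ on a ball have disjoint images, so $B\times\mathcal T$ embeds in $\hat X$. On it $\hat\mu$ is a product $\mu\otimes\nu$, because every branch of order $n$ has weight $d^{-kn}$. We consider only boxes of positive measure. By (F3) and (2.1), there is a countable family of boxes such that any finitely many typical histories of one point lie in a common box.

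For $t\in\mathcal T$, the form $\theta_t=\sum_{n\geq1} t_n^*d\log j$ is bounded, holomorphic and closed on $2B$. Let $h_t$ be a primitive. Put
$$\mathcal R_n=\{t_n:\ t\in\mathcal T,\ t_n(2B)\subset B\}.$$

**Lemma 2.1.** *There is $c>0$ such that $\#\mathcal R_n\ge cd^{kn}$ for all large $n$.*

*Proof.* Take $B'\Subset B$ with $\mu(B')>0$. By mixing, the measure of $\{(x,t):t_n(x)\in B'\}$ has a positive limit. For large $n$ all these $t_n$ belong to $\mathcal R_n$, and each branch accounts for measure at most $d^{-kn}$. ∎

The proof of Theorem A passes through the following weak form of (3).

> **(C)** There is a measurable $u:\hat X\to\mathbf R$ with $\phi(x_0)=u(\hat f\hat x)-u(\hat x)$ almost everywhere.

**Lemma 2.2.** *Assume (C). In any box, for almost every pair $(t,t')$, the function $\operatorname{Re}(h_t-h_{t'})$ is constant on $J\cap B$.*

*Proof.* This is Livšic's argument. Suppose random points $Y_n,Y_n'$ have laws bounded by a fixed multiple of $\hat\mu$, and their distance tends to zero. By Lusin's theorem, $u(Y_n)-u(Y_n')\to0$ in probability.

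Applied to $\hat f^n(x,t)$ and $\hat f^n(x,t')$, this gives $u(x,t)=u(x,t')$ almost everywhere. Applied to $\hat f^{-n}(x,t)$ and $\hat f^{-n}(x',t)$, it gives
$$u(x,t)-u(x',t)=\sum_{n\ge1}\big(\phi(t_nx)-\phi(t_nx')\big)=\operatorname{Re}\big(h_t(x)-h_t(x')\big)$$
almost everywhere. Fubini's theorem and continuity finish the proof. ∎

**Proposition 2.3.** *Suppose (C) fails. There are $\varepsilon>0$, a neighbourhood $\mathcal U$ of $f$, and a family of repelling periodic points $p_w(g)$, holomorphic in $g\in\mathcal U$ and with $p_w(f)\in J$, such that for every $g\in\mathcal U$ the points $p_w(g)$ with $\chi>L(g)+\varepsilon$ are Zariski dense.*

*For $f$ itself, the repelling periodic points of $J$ with $\chi<L-\varepsilon$ are also Zariski dense.*

*Proof.* Fix a box and $B'\Subset B$ of positive measure. Put
$$u(\hat x)=\limsup_{n\to\infty,\ x_{-n}\in B'}\ \sum_{l=1}^n\phi(x_{-l}).$$
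Then $u\circ\hat f=u+\phi$. Since $\int\phi\,d\mu=0$, Atkinson's theorem [At] says that almost every history starting in $B'$ returns to $B'$ infinitely often with a sum of modulus less than $1$. By ergodicity $u>-\infty$ almost everywhere. As (C) fails, $u=+\infty$ almost everywhere.

In a box, the oscillation of $\sum_{l=1}^n\phi\circ t_l$ is bounded independently of $n$ and $t$. So some contraction $\gamma_0\in\mathcal R_{n_0}$ has a fixed point $p_0$ with $\chi(p_0)>L$.

Choose $n$ so large that $\mathcal R_n$ consists of contractions and $\#\mathcal R_n>d^{(k-1)n}$. The finitely many branches in $\{\gamma_0\}\cup\mathcal R_n$ persist as contractions of $\frac32B$ for $g$ near $f$. For a word $w$ in these branches, let $\gamma_w$ be the composition and $p_w(g)$ its fixed point. Backward invariance of $J$ gives $p_w(f)\in J$. Choose $\mathcal U$ and $\varepsilon$ with $\chi(p_0(g))>L(g)+2\varepsilon$ on $\mathcal U$.

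Fix $g$, and let $Y$ be the Zariski closure of the points $p_w(g)$ with $\chi>L(g)+\varepsilon$. As $i\to\infty$, the fixed point of $\gamma_w\gamma_0^i$ tends to $\gamma_w(p_0)$, and its exponent tends to $\chi(p_0)$. Thus $Y$ contains all the $\gamma_w(p_0)$, and hence all the $p_w=\lim_i\gamma_w^i(p_0)$.

So $Y$ contains at least $(\#\mathcal R_n)^q$ fixed points of $g^{nq}$ for each $q$. These fixed points belong to a finite set cut out by equations of degree $d^{nq}+1$. By Bézout's theorem a given hypersurface contains only $O(d^{(k-1)nq})$ of them. Hence $Y=X$.

The last assertion follows in the same way from $-\phi$. ∎

## 3. The affine hull of the covectors is rational

In §§3–4, $f$ is arbitrary. Write $F=\mathbf C(X)$, and let $\Omega^1_F$ be the space of rational 1-forms.

Let $\mathcal A_x\subset T_x^*X$ be the smallest affine subspace containing $\theta(\hat x)$ for $\hat\mu_x$-almost every history. By (2.2), $\mathcal A_x+d\log j(x)\subset f^*\mathcal A_{f(x)}$. Thus $\dim\mathcal A_x$ does not decrease along orbits. By ergodicity it is almost everywhere a constant $r$, and
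$$\mathcal A_x+d\log j(x)=f^*\mathcal A_{f(x)}.\tag{3.1}$$

With positive probability, the covectors of $r+1$ independent histories span $\mathcal A_x$. Affine dependence of holomorphic forms is an analytic condition. Fubini's theorem therefore gives a box and a positive-measure set of **spanning tuples** $(t^0,\dots,t^r)\in\mathcal T^{r+1}$: tuples such that the $\theta_{t^i}(x)$ span $\mathcal A_x$ for $\mu$-almost every $x\in B$.

**Proposition 3.1.** *There are $\alpha\in\Omega^1_F$ and an $r$-dimensional $F$-subspace $V\subset\Omega^1_F$ such that $\mathcal A_x=\alpha(x)+V_x$ almost everywhere. Consequently $f^*V$ spans $V$, and*
$$f^*\alpha\equiv\alpha+d\log j\pmod V.\tag{3.2}$$

*Proof.* Represent an affine $r$-plane in $T_x^*X\simeq\mathbf C^k$ by the Plücker point of the linear span of the vectors $(1,\beta)$, with $\beta$ in the plane. For a spanning tuple put
$$s(x)=(1,\theta_{t^0}(x))\wedge\dots\wedge(1,\theta_{t^r}(x)).$$
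Shrink $B$, keeping $\mu(B)>0$, so that the bounded holomorphic map $s$ has no zero on $2B$.

Identify $x\in\mathbf C^k$ with $(1,x)\in\mathbf C^{k+1}$. By (3.1), there is a square matrix $M(z)$ of homogeneous polynomials of one degree $e$, with $\det M\not\equiv0$, that sends the Plücker point of $\mathcal A_x$ to that of $\mathcal A_{f(x)}$. Put $M_n(z)=M(P^{n-1}z)\cdots M(z)$.

**Step 1: a zero estimate.** Let $Q(z,v)$ be bihomogeneous of bidegree $(b,b)$, $b\geq1$, and suppose $q(x)=Q(x,s(x))$ is not identically zero. Let $\omega$ be the Fubini–Study form. We claim that
$$\int_B[\operatorname{div}q]\wedge\omega^{k-1}\le Cb.\tag{3.3}$$
Here and below $C$ is independent of $Q$, $b$ and $n$.

Put $q_n(x)=Q(P^nx,M_n(x)s(x))$ and $u_n=d^{-n}\log|q_n|$. On $2B$ we have $\big|\log\|P^ix\|\big|\le Cd^i$. Hence $u_n\le Cb$ on $2B$ for all large $n$.

For a lower bound, choose $\delta>0$ and a typical $x\in B$ whose forward orbit visits $B\cap\{|q|>\delta\}$ infinitely often. At these times
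$$|q_n(x)|=|q(f^nx)|\left(\frac{\|P^nx\|}{\|f^nx\|}\cdot\frac{\|M_n(x)s(x)\|}{\|s(f^nx)\|}\right)^b .$$
We have $\|M(z)v\|\ge C^{-1}\|z\|^e\,|\det M(z/\|z\|)|\,\|v\|$. The Birkhoff sums of $\log|\det M(z/\|z\|)|$ along the orbit are $O(n)$. So $u_n(x)\ge-Cb$ for infinitely many $n$.

For such $n$, compactness of psh functions gives $\|u_n\|_{L^1(\frac32B)}\le Cb$. The forms $d^{-n}(f^n)^*\omega$ have uniformly bounded potentials on $2B$. The Chern–Levine–Nirenberg inequality therefore gives
$$\int_B[\operatorname{div}q_n]\wedge(f^n)^*\omega^{k-1}\le Cb\,d^{kn}.\tag{3.4}$$

Let $\gamma\in\mathcal R_n$. The vector $M_n(\gamma x)s(\gamma x)$ is proportional to $s(x)$ for $\mu$-almost every $x\in B$, and hence for all $x\in B$. Thus $q_n\circ\gamma$ is a holomorphic multiple of $q$. The sets $\gamma(B)$ are disjoint, so the left side of (3.4) is at least $\#\mathcal R_n$ times the left side of (3.3). Lemma 2.1 now proves (3.3).

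**Step 2: algebraicity.** By (3.3) and Lelong's inequality, each nonzero $q$ vanishes to order at most $Cb$ at the centre of $B$. The space of such functions thus has dimension $O(b^k)$.

If a ratio $s_1/s_2$ of two coordinates of $s$ were transcendental over $F$, the functions $x^Is_1^is_2^{b-i}$, with $|I|\le b$ and $0\le i\le b$, would be linearly independent. There are at least $b^{k+1}/k!$ of them, a contradiction. So the Zariski closure $\Sigma$ of the graph of $[s]$ is irreducible and generically finite over $X$.

**Step 3: there is only one sheet.** Over a dense Zariski open set, $\Sigma$ is a finite covering whose fibres $\Sigma_x$ consist of affine $r$-planes. Fix $n\ge1$ with $\mathcal R_n\neq\emptyset$. The map $(x,v)\mapsto(f^nx,M_n(x)v)$ sends an open piece of the graph into $\Sigma$, so it preserves $\Sigma$. For general $x$ it maps $\Sigma_x$ injectively, hence bijectively, to $\Sigma_{f^nx}$.

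Take a typical history and a plane $\mathcal A'\in\Sigma_{x_0}$. This plane is the image of a plane in $\Sigma_{x_{-in}}$ for every $i$. Along a subsequence with $x_{-in}\to x_0$, those planes contain bounded covectors $\beta_i$. Therefore $\mathcal A'$ contains
$$(f_{\hat x}^{-in})^*\beta_i+\sum_{l=1}^{in}(f_{\hat x}^{-l})^*d\log j,$$
which tends to $\theta(\hat x)$. So $\mathcal A_x\subset\mathcal A'$ for almost every $x$ and every $\mathcal A'\in\Sigma_x$. The dimensions agree, so $\Sigma_x=\{\mathcal A_x\}$. Thus $\Sigma$ is the graph of a rational map. ∎

## 4. An invariant fibration

Let $K=\{u\in F:du\in V\}$. This field is algebraically closed in $F$, and $f^*K\subset K$.

**Proposition 4.1.** *The space $V$ is spanned by $dK$, so $K$ has transcendence degree $r$. Let $\eta$ be a nonzero rational $r$-form of $K/\mathbf C$, and put $j_K=f^*\eta/\eta\in K^*$. Then*
$$j^m=\lambda\,j_K^m\,\frac{h\circ f}{h}\tag{4.1}$$
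*for some $m\ge1$, $\lambda\in\mathbf C^*$ and $h\in F^*$. In particular, $f$ is exceptional if $r=0$.*

A *valuation* will mean a positive rational multiple of the order along a prime divisor of a smooth projective model. Put $(f_*w)(u)=w(u\circ f)$. Call $w$ *horizontal* if it is trivial on $K^*$. Otherwise $w|_K$ is a valuation of $K$ in the same sense.

Since $K/f^*K$ is finite, $w$ is horizontal if and only if $f_*w$ is. For every $u\in F\setminus K$ there is a horizontal $w$ with $w(u)>0$: take a zero of $u$ on a normal projective model of $F/K$.

**Lemma 4.2.** *Let $w$ be a valuation of $F$ and $R$ an effective divisor on $X$. There are valuations $w_n$ with $f^n_*w_n=w$ and $w_n(R)\to0$.*

*Proof.* Intersecting with an ample class on a model that carries $w$ gives $w(R')\le C_w\deg R'$ for all effective $R'$. The divisor $R'=f^n_*R$ has degree $d^{(k-1)n}\deg R$. Near the centre of $w$ it is defined by the norm of an equation of $R$ valid at all points above that centre. The norm is a product of $d^{kn}$ conjugates, so
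$$d^{kn}\min_{f^n_*w'=w}w'(R)\le w(R')\le C_wd^{(k-1)n}\deg R.\qquad∎$$

*Proof of Proposition 4.1.*

**Step 1: residues.** Let $V^\perp$ be the space of rational vector fields annihilated by $V$. Call $\beta\in\Omega_F^1$ *$V$-regular* along a prime divisor $D\subset X$ if $\beta(\xi)$ is regular along $D$ whenever $\xi\in V^\perp$ is. By duality over the discrete valuation ring of $D$, this means that $\beta$ is congruent modulo $V$ to a form regular along $D$.

Suppose $f^n(D')=D$, with ramification index $e$. Then $\beta$ is $V$-regular along $D$ if and only if $(f^n)^*\beta$ is $V$-regular along $D'$. The forward implication is clear. Conversely, a field $\xi\in V^\perp$ regular along $D$ lifts to a field in $V^\perp$ with a pole of order at most $e-1$ along $D'$. So $\beta(\xi)\circ f^n$ has a pole of order at most $e-1$. Its order is divisible by $e$, so it has no pole.

Let $\mathcal E$ be the set of prime divisors $D$ such that every component of every $f^{-n}(D)$, $n\ge0$, is a pole of $\alpha$. It is finite and backward invariant. Write $t_D$ for a local equation of $D$.

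For $D\notin\mathcal E$, choose $n$ and $D'$ as above with $\alpha$ regular along $D'$, taking $n=0$ when possible. Put
$$q_D=\frac1e\operatorname{ord}_{D'}\prod_{i<n}j\circ f^i.$$
By (3.2), $\alpha-q_D\,d\log t_D$ is $V$-regular along $D$. The sum $\Delta=\sum_{D\notin\mathcal E}q_DD$ is finite.

Call $D$ *negligible* if $D\in\mathcal E$ or $d\log t_D$ is $V$-regular along $D$. Components of preimages of negligible divisors are negligible. If $D\notin\mathcal E$ has coefficient $c_D$ in
$$f^*\Delta-\Delta-\operatorname{div}j,$$
then (3.2) shows that $c_D\,d\log t_D$ is $V$-regular along $D$. So this divisor is supported on negligible divisors.

Its degree is $(d-1)\deg\Delta$. If $\deg\Delta\ne0$, a negligible divisor therefore exists, and we add a rational multiple of it to $\Delta$ to make the degree zero. Now $m\Delta=\operatorname{div}h$ for some $m$ and $h$, and
$$a=j^m\,\frac h{h\circ f}\tag{4.2}$$
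belongs to the group $\mathcal G$ of functions whose zeros and poles are all negligible. Note that $K^*\subset\mathcal G$ and $f^*\mathcal G\subset\mathcal G$.

**Step 2: we may assume $a\in K^*$.** We first show that the torsion-free group $\mathcal G/K^*$ has finite rank. The argument is in the tradition of Darboux, Jouanolou and Ghys.

For $u\in\mathcal G$ and $\xi\in V^\perp$, the poles of $\xi(u)/u$ are bounded by a divisor depending only on $\xi$. So the classes of $d\log u$ modulo $V$ span a complex vector space of finite dimension $n_0$.

Suppose $u_1,\dots,u_{n_0+k+1}\in\mathcal G$ are multiplicatively independent modulo $K^*$. There are $k+1$ combinations $\omega_l=\sum_ic_{li}\,d\log u_i$ in $V$ whose complex coefficient vectors are linearly independent. After renumbering,
$$\omega_0=\sum_{l=1}^sg_l\omega_l,$$
with $g_l\in F$ and with $\omega_1,\dots,\omega_s$ independent over $F$. Differentiating gives $\sum dg_l\wedge\omega_l=0$. Hence each $dg_l$ lies in the span of $\omega_1,\dots,\omega_s$, and $g_l\in K$.

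We obtain $\sum b_i\,d\log u_i=0$ with $b_i\in K$ not all zero. Taking residues gives $\sum b_iw(u_i)=0$ for every horizontal $w$. But the vectors $(w(u_i))_i$ span $\mathbf Q^{n_0+k+1}$, since no nontrivial monomial in the $u_i$ lies in $K$. This is a contradiction.

Next, $u\mapsto(u\circ f)/u$ is injective on $F^*/K^*$. Indeed, suppose $(u\circ f)/u\in K^*$ and $u\notin K$. Choose a horizontal $w$ with $w(u)>0$. Every $w'$ with $f^n_*w'=w$ satisfies $w'(u)=w(u)$. This contradicts Lemma 4.2 for the divisor of zeros of $u$.

The map is therefore bijective on $(\mathcal G/K^*)\otimes\mathbf Q$. After changing $m$ and $h$, we have $a\in K^*$ in (4.2).

By (2.1) and (4.2),
$$m\,\theta(\hat x)=d\log h(x_0)+\sum_{n\ge1}(f_{\hat x}^{-n})^*d\log a .$$
The span of $dK$ is generically invariant under inverse branches, so the series lies in it. Thus $V$ is contained in that span, and hence equals it. If $r=0$, then $a$ is constant and we are done. Assume now $r\ge1$.

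**Step 3: comparison of $a$ with $j_K$.** We use the valuative form of the discriminant in the canonical bundle formula of Kawamata and Ambro. No positivity theorem is needed.

Put $\Omega=(dx)^m/h$, so that $f^*\Omega=a\Omega$. Define
$$A_\Omega(t\operatorname{ord}_D)=t\Big(1+\frac1m\operatorname{ord}_D\Omega\Big).$$
Define $A_\eta$ on valuations of $K$ in the same way, with $m=1$. The ramification formula gives
$$A_\Omega(f_*w)=A_\Omega(w)+\frac{w(a)}m,\qquad A_\eta(f_*v)=A_\eta(v)+v(j_K).\tag{4.3}$$

Let $R$ be the polar divisor of $\Omega$ on $X$. Since $X$ is smooth, $A_\Omega(w')\ge-w'(R)/m$ for every $w'$. Lemma 4.2 and (4.3) therefore give
$$A_\Omega(w)\ge0\quad\text{for horizontal }w.\tag{4.4}$$

For a valuation $v$ of $K$ put $b(v)=\inf\{A_\Omega(w):w|_K=v\}$. To compute it, rescale so that $v=\operatorname{ord}_D$ on a smooth projective model $Y$ of $K$. Take a smooth projective model $\pi:\tilde X\to Y$ of $F$ on which $\operatorname{div}\Omega$ and $\pi^*D$ together have simple normal crossing support $\sum E_i$. A reduced simple normal crossing pair is log canonical, so
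$$A_\Omega(w)\ge\sum_iw(E_i)\,A_\Omega(\operatorname{ord}_{E_i}).$$

If $w|_K=v$, only components that are horizontal or dominate $D$ contribute. Moreover $\sum m_iw(E_i)=1$, where $m_i$ is the multiplicity of $E_i$ in $\pi^*D$. By (4.4),
$$b(v)=\min_{\pi(E_i)=D}\frac{A_\Omega(\operatorname{ord}_{E_i})}{m_i}\in\mathbf Q .$$

Fix one model $\pi:\tilde X\to Y$ on which $\operatorname{div}\Omega$ has simple normal crossings. Over a dense open set $Y_0$, the morphism $\pi$ and all strata of $\operatorname{div}\Omega$ are smooth, and $\eta$ has no zero or pole. The formula gives $b(\operatorname{ord}_D)=1=A_\eta(\operatorname{ord}_D)$ whenever $D$ meets $Y_0$. All but finitely many prime divisors of $X$ are horizontal or dominate such a $D$. Hence
$$\mathcal M=\sum_{D\subset X\text{ not horizontal}}(b-A_\eta)(\operatorname{ord}_D|_K)\,D$$
is a $\mathbf Q$-divisor.

The map $f_*$ sends $\{w:w|_K=v\}$ *onto* $\{w:w|_K=f_*v\}$. Indeed, $f^*K$ is algebraically closed in $f^*F$, so $K$ and $f^*F$ are linearly disjoint over $f^*K$. Valuations of these two fields that agree on $f^*K$ therefore have a common extension to their compositum, and then to $F$.

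It follows from (4.3) that $b(f_*v)=b(v)+v(a)/m$. Thus
$$f^*\mathcal M-\mathcal M=\tfrac1m\operatorname{div}a-\operatorname{div}j_K .$$
Taking degrees gives $\deg\mathcal M=0$, so a multiple of $\mathcal M$ is principal. A power of $a/j_K^m$ is therefore a constant times $(h'\circ f)/h'$ for some $h'\in F^*$. Together with (4.2), this proves (4.1). ∎

## 5. Condition (C) implies that $f$ is exceptional

Assume (C), and suppose $r\ge1$. Choose a spanning tuple $(t^0,\dots,t^r)$ such that Lemma 2.2 applies to its pairs and the histories $(x,t^i)$ are typical for almost every $x\in B$. For suitable constants $c_i$, the holomorphic functions
$$z_i=\sqrt{-1}\,(h_{t^i}-h_{t^0}-c_i),\qquad 1\le i\le r,$$
are real on $J\cap B$.

Choose a typical $x\in J\cap B$. Near $x$ the $dz_i$ form a basis of $V$, and $\eta=e^\beta dz$, where $\beta$ is holomorphic and $dz=dz_1\wedge\dots\wedge dz_r$.

Let $t$ be $t^0$ or $t^1$. By (4.1) and (2.1),
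$$\theta_t(x)=\frac1m\,d\log h(x)-\lim_{n\to\infty}d\log\frac{t_n^*\eta}{\eta}(x).\tag{5.1}$$
Restrict to a subsequence with $t_n(x)\to x$. Since $t_n$ preserves $V$, we have $z\circ t_n=\Phi_n(z)$ near $x$, for a holomorphic germ $\Phi_n$ at $z(x)\in\mathbf R^r$.

The branch $t_n$ maps $J$ into $J$. So the holomorphic map $\Phi_n(z)-\overline{\Phi_n(\bar z)}$ vanishes on $J$ near $x$. By (F1) it vanishes identically. Hence $\Phi_n$ has real Taylor coefficients.

Now $t_n^*\eta/\eta=e^{\beta\circ t_n-\beta}\det D\Phi_n(z)$, and $t_n^*d\beta\to0$ at $x$. Put $W=\sum_i\mathbf R\,dz_i(x)$. The covector $d\log\det D\Phi_n(z)$ at $x$ lies in $W$, so (5.1) gives
$$\theta_t(x)\in\tfrac1m\,d\log h(x)+d\beta(x)+W.$$
Subtracting the two cases gives
$$-\sqrt{-1}\,dz_1(x)=\theta_{t^1}(x)-\theta_{t^0}(x)\in W.$$
This contradicts the complex linear independence of the $dz_i(x)$. Therefore $r=0$, and $f$ is exceptional by Proposition 4.1. ∎

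## 6. Condition (6) implies (C)

The use of arithmetic equidistribution follows Huguin [Hu], and the use of complex conjugation follows [JXZ, Zh]. We need Yuan's theorem [Yu]: if $g$ is an endomorphism over a number field $H_1\subset\mathbf C$, the $\operatorname{Gal}(\overline{\mathbf Q}/H_1)$-orbits of a generic sequence of periodic points equidistribute towards $\mu_g$. *Generic* means that each proper $\overline{\mathbf Q}$-subvariety contains only finitely many terms.

Suppose that (6) holds and (C) fails. Take the points $p_w$ of Proposition 2.3. Let $\rho_w$ be the Jacobian at $p_w$ of the iterate corresponding to the word $w$.

**Step 1: specialization.** Let $Z$ be a hypersurface containing the set excluded in (6). Enlarge $H$ so that it is stable under conjugation and contains $i=\sqrt{-1}$ and the coefficients of $f$ and $Z$. Write $H=\mathbf Q(i,\tau^0,y)$, where $\tau^0$ is a real transcendence basis and $y$ is real and algebraic over $\mathbf Q(\tau^0)$.

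On a small polydisc $U$ centred at $\tau^0$, continue $y$ to a simple root $y(\tau)$ of its minimal polynomial. It is real for real $\tau$. This gives holomorphic families $f_\tau\in\mathcal U$ and $Z_\tau$.

A holomorphic function on $U$ that is algebraic over $\overline{\mathbf Q}(\tau)$ and vanishes at $\tau^0$ vanishes identically. Otherwise the nonzero constant term of its minimal polynomial would vanish at $\tau^0$. So $p_w(f)\in Z$ implies $p_w(f_\tau)\in Z_\tau$ for all $\tau$. For every other word, some function
$$R_w(\tau)=\big(\rho_w(\tau)\,\overline{\rho_w(\bar\tau)}\big)^{m_w},\qquad m_w\geq1,$$
satisfies a nontrivial equation $\sum_{l\le D_0}a_lR_w^l=0$ with $a_l\in\mathbf Q[i,\tau,y(\tau)]$.

Fix a rational point $\tau^1\in U$. Put $g=f_{\tau^1}$ and $H_1=\mathbf Q(i,y(\tau^1))$. This number field is stable under conjugation and contains all Taylor coefficients of the $a_l$ at $\tau^1$. Taking the terms of lowest order in the equation shows that $R_w(\tau^1)$ has degree at most $D_0$ over $H_1$.

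Proposition 2.3 now gives a generic sequence $(p_n)$ of periodic points of $g$, and integers $m_n\ge1$, such that
$$\chi(p_n)>L(g)+\varepsilon,\qquad [H'_n:H_1]\le D_0,\quad\text{where } H_n'=H_1\big(|\rho(p_n)|^{2m_n}\big).$$

**Step 2: equidistribution of whole cycles.** The proportion of the cycle of $p_n$ lying in any given proper $\overline{\mathbf Q}$-subvariety tends to zero. If not, take an irreducible counterexample $Y$ of minimal dimension. Each $g^l(Y)$ contains at least the same proportion as $Y$. Intersections of distinct images contain proportions tending to zero, so there are only finitely many distinct images. Their union then contains infinitely many $p_n$, a contradiction.

Let $\nu_n$ be the uniform measure on the cycle of $p_n$, averaged over $\operatorname{Gal}(\overline{\mathbf Q}/H_1)$. Fix a continuous test function and an error bound. By Yuan's theorem, the periodic points whose Galois average differs from the $\mu_g$-integral by more than that bound are not Zariski dense. The preceding paragraph therefore gives $\nu_n\to\mu_g$.

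Define $\nu_n'$ in the same way over $H_n'$. It is $g$-invariant and satisfies $\nu_n'\le D_0\nu_n$. By ergodicity of $\mu_g$, also $\nu_n'\to\mu_g$.

**Step 3: contradiction.** Write $\rho=\rho(p_n)$. For $\sigma\in\operatorname{Gal}(\overline{\mathbf Q}/H_n')$ we have $|\sigma\rho|\,|\sigma\bar\rho|=|\rho|^2$. The field $H_n'$ is stable under conjugation, so $\log|\sigma\rho|$ and $\log|\sigma\bar\rho|$ have the same average over $\sigma$. This average is thus $\log|\rho|$, which means that
$$\chi(p_n)=\int\log|\operatorname{Jac}g|\,d\nu_n'.$$
The integrand is upper semicontinuous, so $\limsup\chi(p_n)\le L(g)$. This is a contradiction. ∎

## 7. Exceptional maps are quotients of affine maps

**Proposition 7.1.** *If $f^*\Omega=\lambda\Omega$ for a nonzero rational $m$-canonical form $\Omega$, then (2) holds. Moreover $|\lambda|^{2/m}\in\{d^k,d^{k+1},\dots,d^{2k}\}$.*

*Proof.*

**Step 1: the orbifold.** Let $Z$ be the support of $\operatorname{div}\Omega$, and put $A(D)=1+\frac1m\operatorname{ord}_D\Omega$. Then $A(D)=e_DA(f(D))$, where $e_D$ is the ramification index along $D$.

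If some iterated preimage of $D$ has a component outside $Z$, then $A(D)$ is the reciprocal of a positive integer. The remaining divisors form a finite backward invariant set, which $f$ permutes. Each of them satisfies $(f^n)^*D=d^nD$ for some $n\geq1$, so $A(D)=0$. Thus $A(D)=1/n_D$, with
$$n_D\in\{1,2,\dots,\infty\},\qquad n_{f(D)}=e_Dn_D.$$
This is the parabolic orbifold condition. In particular, $Z$ contains $f(Z)$ and the critical values of all iterates.

**Step 2: the covering.** Choose a repelling point $p\in J\setminus(Z\cup E)$ of period $\ell$, and put $\delta=d^\ell$. Write the moduli of its eigenvalues as $\delta^{a_1},\dots,\delta^{a_k}$, and give the coordinate $x_i$ weight $a_i>0$.

The Poincaré–Dulac theorem gives a polynomial automorphism $N$, whose $i$-th component is weighted homogeneous of weight $a_i$, and a holomorphic map $\Psi:\mathbf C^k\to X$ such that
$$f^\ell\Psi=\Psi N,\qquad\Psi(0)=p,\qquad\det D_0\Psi\ne0.$$
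On polynomials of weight $a$, all eigenvalues of $N^*$ have modulus $\delta^a$.

Since $\Psi=f^{\ell n}\Psi N^{-n}$, its fibres are discrete. By (F2) its image is $X\setminus E$. The coefficient of $\Psi^*\Omega$ is holomorphic and nonzero at $0$ and is an eigenfunction of $N^*$. It is therefore constant.

Let $\psi$ be $\Psi$ or $f\Psi$. We need three facts.

**(a)** *If $\psi(y)\notin Z$, every point of $f^{-n}(\psi(y))$ is the value at $y$ of a holomorphic $\psi':\mathbf C^k\to X$ with $f^n\psi'=\psi$.*

Indeed, $\psi$ has discrete fibres and $\psi^*\Omega$ has no zeros or poles. So $\psi$ ramifies to order exactly $n_D$ above each divisor $D$ that it meets. The ramification indices of $f^n$ above $D$ divide $n_D$. The pulled-back covering of $\mathbf C^k\setminus\psi^{-1}(Z)$ thus has trivial monodromy around every meridian, and so is trivial. Its sections extend by Riemann's theorem.

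**(b)** *The holomorphic maps $\psi':\mathbf C^k\to X$ with $f^n\psi'=f^i\psi$ for some $0\le i\le n$ form a normal family.*

This is Ueda's argument [Ue]. Fix a lift $\tilde\psi$ to $\mathbf C^{k+1}\setminus0$, and choose lifts with $P^n\tilde\psi'=P^i\tilde\psi$. Then $G\circ\tilde\psi'=d^{i-n}G\circ\tilde\psi$ is locally uniformly bounded, and Montel's theorem applies.

**(c)** *If $\psi(y)=\Psi(y')\notin Z$, the germ $g=\Psi^{-1}\psi$ sending $y$ to $y'$ extends to $\mathbf C^k$.*

By (a), the germs $\Psi N^{-n}g$ extend to maps $\psi_n$ with $f^{\ell n}\psi_n=\psi$. They converge to $p$ near $y$, hence locally uniformly on $\mathbf C^k$ by (b). On any ball, $N^n\Psi^{-1}\psi_n$ gives the extension for large $n$, using the local inverse of $\Psi$ at $0$.

By (c), applied in both directions, the group $\Gamma=\{g\in\operatorname{Aut}\mathbf C^k:\Psi g=\Psi\}$ is transitive on the fibres over $X\setminus Z$. It is then transitive on all fibres. To see this, take two points of a fibre and a small ball about their image, so that each is the only point of the fibre in its component of the preimage of the ball. Since $\Psi$ is open, these components meet a common fibre over $X\setminus Z$. An element of $\Gamma$ therefore sends one component to the other, and hence one point to the other.

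Also by (c), $f\Psi=\Psi\Lambda$ for a holomorphic $\Lambda$. It is an automorphism, because $\Lambda^\ell N^{-1}$ preserves $\Psi$ and so belongs to $\Gamma$. It remains to make $\Gamma$ and $\Lambda$ affine.

**Step 3: a Lie group.** Let $\Gamma_\infty$ be the group of automorphisms $g$ with $f^n\Psi g=f^n\Psi$ for some $n$. It equals $\bigcup_nN^{-n}\Gamma N^n$ and is normalized by $N$ and $\Lambda$. It preserves $\Psi^*\Omega$ and $\tilde T=\Psi^*T$.

Let $\mathcal S=\Gamma_\infty\cup\{N^{-n}\Lambda N^n:n\ge0\}$. By (b), the maps $\Psi g$, $g\in\mathcal S$, are equicontinuous. So there are balls $B_2\subset B_1$ centred at $0$ such that
$$g\in\mathcal S,\quad g(0)\in B_2\ \Longrightarrow\ g(B_2)\subset B_1.\tag{7.1}$$
For $g\in\mathcal S$, apply this to $N^{-n}gN^n$ with $n$ large. It gives $|g_i\circ N^n|\le\delta^{a_in+o(n)}$ on $B_2$. By Cauchy's estimates, $g_i$ contains only monomials of weight at most $a_i$.

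Polynomial maps with this property and nonzero Jacobian are block triangular automorphisms. They form a complex Lie group $\mathcal P$. Let $\mathcal H$ be the closure of $\Gamma_\infty$ in $\mathcal P$. Its real Lie algebra $\mathfrak h$ is invariant under $N$, so $\mathfrak h=\bigoplus_{a\ge0}\mathfrak h_a$. Here the $i$-th component of a vector field in $\mathfrak h_a$ has weight $a_i-a$.

Put $\tilde J=\operatorname{supp}\tilde T^k$. By (F2), $\Gamma_\infty\cdot0$ is dense in $\tilde J$ near $0$. By (7.1) and preservation of volume, $\{g\in\Gamma_\infty:g(0)\in B_2\}$ is relatively compact in $\mathcal P$. Hence $\tilde J$ coincides near $0$ with the orbit $\mathcal H\cdot0$.

This orbit is therefore an embedded manifold, and the invariant measure $\tilde T^k$ has a smooth positive density on it. Since $N^*\tilde T^k=\delta^k\tilde T^k$, evaluation at $0$ gives
$$\sum_aa\,\dim_{\mathbf R}\mathfrak h_a(0)=k.\tag{7.2}$$
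Moreover $\mathfrak h(0)$ spans $\mathbf C^k$ over $\mathbf C$. Otherwise the orbit of the complexified algebra would put $\tilde J$ locally in a proper complex submanifold, contradicting (F1).

**Step 4: the weights are $\frac12$ and $1$.** First we show $a_i\ge\frac12$. Take a typical history with $x_0=\Psi(y)$. By (a), $f_{\hat x}^{-\ell n}\Psi$ extends to a map $\psi_n$ on $\mathbf C^k$. The maps $\psi_nN^n$ form a normal family by (b), and they pull $\Omega$ back to $\Psi^*\Omega$.

Along a subsequence with $x_{-\ell n}\to x_0\notin Z$, their differentials at $N^{-n}y$ are thus bounded, with determinants bounded below. By (F3),
$$\|D_yN^{-n}\|\le C\|D_y\psi_n\|=O(\delta^{-n/2}e^{\varepsilon n})$$
along this subsequence, for every $\varepsilon>0$. The block triangular matrix $D_yN^{-n}$ has eigenvalues of moduli $\delta^{-a_in}$. So $a_i\ge\frac12$.

Next let $\xi\ne0$ be a constant vector. Suppose it involves only coordinates of weight at least $a$, and that coordinates of those weights occur only linearly in $N$. Then
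$$N^{-n}(x+s\xi)=N^{-n}x+s\xi_n,\qquad\|\xi_n\|\le\delta^{-an+o(n)}.$$
Since $N^*\tilde T=\delta\tilde T$, the slice of $\tilde T$ on the line $x+\mathbf C\xi$ has mass $O(\delta^n)$ in a disc of radius $\delta^{an-o(n)}$. Some such slice is nonzero. Otherwise a potential of $\tilde T$ would be harmonic in the direction $\xi$, and convolution would give $\tilde T^k=0$.

A nonzero measure on $\mathbf C$ has at least linear growth if it is invariant under real translations, and quadratic growth if it is invariant under all translations. Hence
$$\xi\in\mathfrak h\Rightarrow a\le1,\qquad\mathbf C\xi\subset\mathfrak h\Rightarrow a\le\tfrac12.\tag{7.3}$$

For the largest weight $a$, the space $\mathfrak h_a$ is nonzero and consists of constant fields. So all weights lie in $[\frac12,1]$. Write $(z,w)\in\mathbf C^{k_1}\times\mathbf C^{k_2}$, where $z$ collects the coordinates of weight $\frac12$.

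The coordinates $w$ occur only linearly in $N$. The fields in $W=\bigoplus_{a>1/2}\mathfrak h_a$ are constant and span $\mathbf C^{k_2}$ over $\mathbf C$. By (7.3), $W$ contains no complex line, so $\dim_{\mathbf R}W=k_2$. The left side of (7.2) is now at most $\frac12\cdot2k_1+k_2=k$. Equality forces every coordinate of $w$ to have weight $1$, and $\mathfrak h_{1/2}(0)=\mathbf C^{k_1}$.

Since $(\det DN)^m=\lambda^\ell$, we obtain $|\lambda|^{2/m}=d^{k+k_2}$.

**Step 5: affine coordinates.** The fields in $\mathfrak h_{1/2}$ have the form $\zeta\,\partial_z+\beta(z)\,\partial_w$ with $\beta$ linear, and every $\zeta$ occurs. Taking brackets gives $\beta'(\zeta)-\beta(\zeta')\in W$. If $\zeta=0$, the image of $\beta$ is a complex subspace of $W$, so $\beta=0$. We can therefore write
$$\beta(z)=b_1(\zeta,z)+b_2(\zeta,z),$$
with $b_1$ complex linear and $b_2$ antilinear in $\zeta$.

Replace $(\zeta,\zeta')$ by $(i\zeta,i\zeta')$ in the bracket relation and subtract. This gives $b_1(\zeta,\zeta')-b_1(\zeta',\zeta)\in W$. The expression is complex bilinear, so it vanishes. The change of coordinates $w\mapsto w-\frac12b_1(z,z)$ then makes $b_1=0$.

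An element of $\mathcal P$ is affine except for a possible quadratic term $q(z,z)$ in its $w$-component. When it acts on $\mathfrak h_{1/2}$, this contributes the term $2q(\zeta,z)$, which is complex linear in $\zeta$. So $q=0$ for every element normalizing $\mathfrak h$. In particular $\Lambda$ and all elements of $\Gamma$ are affine. ∎

## 8. Proofs of the main results

**Theorem A.** Assume (1), and write $\Omega=(dx)^m/h$. Proposition 7.1 gives (2). The identity $j^m=\lambda\,(h\circ f)/h$ gives (3), with $L=\frac1m\log|\lambda|$. At a point of period $n$ outside $\operatorname{div}\Omega$ we have $\rho(p)^m=\lambda^n$, which gives (4).

Applying Proposition 7.1 to $f^\sigma$, for $\sigma\in\operatorname{Aut}(\mathbf C)$, shows that the numbers $\sigma(\lambda)$ are bounded. So $\lambda$ is algebraic, and (5) holds with the field $\mathbf Q(\lambda^{1/m},e^{2\pi i/m})$. Also (5) implies (6), since $|\rho|^2=\rho\bar\rho$.

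Conversely, each of (2), (3), (4) and (6) implies (C). For (3) this is immediate. For (4) it follows from Proposition 2.3, and for (6) it is §6. Under (2), the formula $u(\Psi(y))=\log|\det D_y\Psi|$ defines a function that is finite $\mu$-almost everywhere, and
$$\log|j|=\log|\det D\Lambda|+u\circ f-u.$$
By Birkhoff's theorem and recurrence, the constant equals $L$. Finally, (C) implies (1) by §5. ∎

**Corollary B.** By §5, (C) fails, so the first assertion follows from Proposition 2.3. If the finite values of $\chi$ lay in the $\mathbf Q$-span of real numbers $c_1,\dots,c_s$, then (6) would hold with $H=\mathbf Q(e^{c_1},\dots,e^{c_s})$ and $D_0=1$. ∎

**Corollary C.** By Theorem A, $f$ is exceptional. Suppose $E\ne\emptyset$. A component $E_1$ of $E$ is totally invariant under some $f^n$. The restriction of $f^n$ to $E_1$ has degree $d^{n\dim E_1}<d^{nk}$, so $E_1$ lies in the critical set of $f^n$. Periodic points of a polarized endomorphism are Zariski dense [Fa], so $E_1$ contains one. There $\rho=0$, contrary to the hypothesis.

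Thus $E=\emptyset$ and $\Psi$ is surjective. The volume form $|\Omega|^{2/m}$ is then locally integrable on $X$. Integrating its transformation law gives $|\lambda|^{2/m}=d^k$, so $L=\frac k2\log d$. By [BeD], $f$ is a Lattès map. ∎

## References

- **[At]** G. Atkinson, *Recurrence of co-cycles and random walks*, J. London Math. Soc. 13 (1976).
- **[AL]** R. Auffarth, G. Lucchini Arteche, *Smooth quotients of abelian varieties by finite groups*, Ann. Sc. Norm. Super. Pisa 21 (2020).
- **[BeD]** F. Berteloot, C. Dupont, *Une caractérisation des endomorphismes de Lattès par leur mesure de Green*, Comment. Math. Helv. 80 (2005).
- **[BrD]** J.-Y. Briend, J. Duval, *Exposants de Liapounoff et distribution des points périodiques d'un endomorphisme de $\mathbf{CP}^k$*, Acta Math. 182 (1999).
- **[DS1]** T.-C. Dinh, N. Sibony, *Sur les endomorphismes holomorphes permutables de $\mathbf P^k$*, Math. Ann. 324 (2002).
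- **[DS2]** T.-C. Dinh, N. Sibony, *Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings*, Lecture Notes in Math. 1998 (2010).
- **[Du]** C. Dupont, *Bernoulli coding map and almost sure invariance principle for endomorphisms of $\mathbf P^k$*, arXiv:0712.0521.
- **[Fa]** N. Fakhruddin, *Questions on self maps of algebraic varieties*, J. Ramanujan Math. Soc. 18 (2003).
- **[Hu]** V. Huguin, *Rational maps with rational multipliers*, J. Éc. polytech. Math. 10 (2023).
- **[JSX]** Z. Ji, J. Song, J. Xie, *Exceptional maps and abelian points in backward orbits*, arXiv:2609.24701.
- **[JX]** Z. Ji, J. Xie, *Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics*, Forum Math. Pi 11 (2023).
- **[JXZ]** Z. Ji, J. Xie, G.-R. Zhang, *Space spanned by characteristic exponents*; see also [Zh, Theorem 1.3].
- **[Mi]** J. Milnor, *On Lattès maps*, in Dynamics on the Riemann Sphere, EMS (2006).
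- **[MYY]** J. Moraga, J. I. Yáñez, W. Yeong, *Polarized endomorphisms of log Calabi–Yau pairs*, arXiv:2406.18092.
- **[Ro]** F. Rong, *Lattès maps on $\mathbf P^2$*, arXiv:0909.2472.
- **[Ue]** T. Ueda, *Critical orbits of holomorphic maps on projective spaces*, J. Geom. Anal. 8 (1998).
- **[Yu]** X. Yuan, *Big line bundles over arithmetic varieties*, Invent. Math. 173 (2008).
- **[Zd1]** A. Zdunik, *Parabolic orbifolds and the dimension of the maximal measure for rational maps*, Invent. Math. 99 (1990).
- **[Zd2]** A. Zdunik, *Characteristic exponents of rational functions*, Bull. Pol. Acad. Sci. Math. 62 (2014).
- **[Zh]** G.-R. Zhang, *Multiplier lengths of rational maps and finitely generated fields*, arXiv:2612.16712.
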